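\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lambda_c}
\newcommand{\oxi}{\overline{\xi}}

\begin{document}

\title{On the Maximal Displacement and Lifetime of\\ Critical Contact Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the contact process and oriented percolation on $\Z^d$, with a symmetric neighborhood of finite range, started from one infected site. Let $\tau$ be the extinction time and $M$ the largest distance that the infection ever reaches. We show that in every dimension $d\ge1$ there exists $\eps>0$ such that, at the critical point and uniformly below it,
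\[
P(\tau>t)\le Ct^{-\eps}\qquad\text{and}\qquad P(M\ge r)\le Cr^{-\eps}.
\]
Bezuidenhout and Grimmett proved in 1990 that the critical process dies out. Power bounds were known for nearest neighbor models in dimension one and for mean-field models above dimension four. As consequences, the density and the tail of the total size of the critical process decay polynomially, and the survival probability is H\"older continuous at the critical point.
\end{abstract}

\section{Introduction and Main results}

For branching systems it is well understood how far a population spreads before it dies out. Fleischman and Sawyer \cite{FS} found the exponential tail of the maximal displacement $M$ of subcritical branching Brownian motion. Neuman and Zheng \cite{NZ} proved the analogous result for subcritical branching random walk, and compared $M$ with the maximal displacement up to a given generation. Their conjecture on the latter was confirmed by Hou and Zhang \cite{HZ}. A critical branching random walk survives for $n$ generations with probability of order $1/n$, and Lalley and Shao \cite{LS} showed that $P(M\ge r)$ is then asymptotic to a multiple of $r^{-2}$.

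One reason for wanting such estimates, emphasized in \cite{NZ}, is the study of phase transitions in spatial epidemics, where a branching process serves as an envelope for the infected set \cite{Lalley,LPZ}. At the critical point of the epidemic itself the envelope is supercritical, and the comparison gives no decay. This paper treats that critical point for the basic susceptible-infected-susceptible epidemic, Harris's contact process \cite{Harris}, and for its discrete time version, oriented percolation. Both are branching random walks in which particles at the same site merge.

Bezuidenhout and Grimmett \cite{BG} proved that the critical contact process dies out; see \cite{BGray} for finite range models and \cite{GH} for oriented percolation. The survival probability is expected to decay as a power of time in every dimension \cite{Hin}, but these proofs give no such bound. Power bounds have been obtained in two settings. For nearest neighbor models in $d=1$, Duminil-Copin, Tassion and Teixeira \cite{DTT} derived them from a box-crossing property, which relies on planarity. For $d>4$, when the range or the dimension is large, the lace expansion gives mean-field behavior \cite{NY,Sakai}, and for spread-out models one recovers the orders $1/t$ and $r^{-2}$ of branching random walk \cite{HHS,HH,HP}. To our knowledge, no power bound has been published in dimensions $2$, $3$ or $4$. We prove one in all dimensions.

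\medskip
\textbf{The model:} Fix $d\ge1$ and a finite set $D\subset\Z^d$ that contains a nonzero point and is invariant under permutations and sign changes of the coordinates. Write $\|\cdot\|$ for the supremum norm and $R=\max_{z\in D}\|z\|$. We treat two models together, through their graphical representations \cite{Liggett}.
\begin{itemize}
\item[\bf(CP)] \emph{Contact process.} Time runs over $[0,\infty)$ and $0\notin D$. Each site $x$ carries a Poisson process of recoveries of rate $1$ and, for each $z\in D$, a Poisson process of arrows from $x$ to $x+z$ of rate $\lambda$. These are all independent. A path moves forward in time without meeting a recovery, and may jump along arrows.
\item[\bf(OP)] \emph{Oriented percolation.} Time runs over $\Z_+$. For each $z\in D$ the arrow from $(x,t)$ to $(x+z,t+1)$ is present with probability $\lambda$, independently of all others. A path follows arrows.
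\end{itemize}
Let $\xi^A_t$ be the set of sites reached at time $t$ by a path from $A\times\{0\}$, and let $\xi_t=\xi^{\{0\}}_t$. The lifetime and the maximal displacements are
\[
\tau=\inf\{t:\xi_t=\emptyset\},\qquad M_t=\max\{\|y\|:\ y\in\xi_s,\ s\le t\},\qquad M=\sup_tM_t .
\]
Set
\[
\theta(t)=\theta_\lambda(t)=P(\tau>t),\qquad \lc=\sup\{\lambda: P(\tau=\infty)=0\}.
\]
It is classical that $1/|D|\le\lc<\infty$, and that $\lc<1$ for (OP).

\paragraph{Notation.} Recoveries and arrows are called \emph{marks}, and each is attached to the site where it starts. The filtration of the marks, with the usual augmentation, is $(\F_t)$. A process is \emph{restricted} to $B\subset\Z^d$ if only paths that stay in $B$ are used. We write $\Lambda_r=\{y:\|y\|\le r\}$ and, for $\sigma\in\{-1,1\}^d$,
\[
O_\sigma=\{y\in\Z^d:\sigma_ky_k\ge0\text{ for all }k\}.
\]
Constants $c,C\in(0,\infty)$ may change from line to line. They depend only on $D$ and on the choice of model, and never on $\lambda$.

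\medskip
Our main result is the following.

\begin{theorem}\label{thm-main}
For both models and every $d\ge1$, there exists $\eps=\eps(D)\in(0,1)$ such that for all $\lambda\le\lc$,
\begin{itemize}
\item[\bf(a)] $P(\tau>t)\le Ct^{-\eps}$ for all $t\ge1$;
\item[\bf(b)] $P(M\ge r)\le Cr^{-\eps}$ for all $r\ge1$.
\end{itemize}
\end{theorem}

\begin{remark}
A power is the correct order in (a): the classical inequality $E|\xi_t|\ge1$ at $\lc$, with the linear bound on the speed of infection, gives $\theta_{\lc}(t)\ge ct^{-d}$. Our $\eps$ is very small. Simulations suggest that the true exponents are about $0.16$, $0.45$ and $0.73$ for $d=1,2,3$ \cite{Hin}. We do not prove that an exponent exists.
\end{remark}

\begin{remark}
The proof does not use the theorem of \cite{BG}, and so proves it again. It does borrow from \cite{BG} the use of positive correlations and symmetry to steer a block construction. Lemma \ref{lem-time} is a quantitative form of the classical restart argument \cite{Durrett}. The main new points are that the fully infected boxes of \cite{BG} can be replaced by seeds whose cost does not grow with the scale, and that slow decay of $\theta$ forces $M_t$ to grow polynomially.
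\end{remark}

\begin{remark}
For epidemics with permanent immunity and a fixed infectious period, that is, for unoriented percolation, extinction at criticality in all dimensions was obtained only recently, through an inequality conjectured by Kozma and Nitzan; see \cite{Gouere}. We do not use that inequality. Our argument depends on the direction of time and does not apply to that model.
\end{remark}

Theorem \ref{thm-main} also controls the other usual quantities, and the behavior on either side of $\lc$. Let $\Sigma$ be the total size of the epidemic, namely $\int_0^\infty|\xi_t|\,dt$ for (CP) and $\sum_t|\xi_t|$ for (OP).

\begin{theorem}\label{thm-near}
Let $\eps$ be as in Theorem \ref{thm-main}.
\begin{itemize}
\item[\bf(a)] For $\lambda\le\lc$ and $t,v\ge1$, we have $P(0\in\xi^{\Z^d}_t)\le Ct^{-\eps}$ and $P(\Sigma\ge v)\le Cv^{-\eps/(d+1)}$.
\item[\bf(b)] For $\lambda>\lc$, we have $P(\tau=\infty)\le C(\lambda-\lc)^{\eps/(d+2)}$.
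\item[\bf(c)] For (OP), $\lambda<\lc$ and $r\ge1$, we have $P(M\ge r)\le2\exp\big(-c(\lc-\lambda)^{1/\eps}r\big)$.
\end{itemize}
\end{theorem}

Part (c) is an interacting counterpart of the exponential upper bound in \cite{NZ}. Its content is that the rate vanishes at most polynomially as $\lambda\uparrow\lc$.

\paragraph{Organization of the paper:}
Section \ref{sec-heur} describes the strategy. Section \ref{sec-launch} contains two inequalities for processes launched from a random set of points. In Section \ref{sec-growth} we show that slow decay of $\theta$ makes the maximal displacement grow regularly, and in Section \ref{sec-block} that it then implies survival. Both theorems are proved in Section \ref{sec-proof}.

\section{Heuristics for Theorem \ref{thm-main}}\label{sec-heur}

Nothing in this section is used later. Suppose that $\theta(t)\ge t^{-\eps}$ for some large $t$ and a tiny $\eps$. Then most scales $n\le t$ satisfy
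\[
\sum_{s\le n}\theta(s)\le Cn\theta(n)\qquad\text{and}\qquad\theta(Kn)\approx\theta(n),
\]
where $K$ is a large constant. By the second property, an infection that has reached age $n$ will very likely reach age $Kn$. Call it a \emph{seed}.

The first property says that seeds are cheap. Choose an infected site, follow its descendants until they die out or reach age $n$, and repeat. We need about $1/\theta(n)$ attempts, and each lasts about $n\theta(n)$ on average. So any infection that persists for a large multiple of $n$ is very likely to produce a new seed. We can even insist on any property that a fixed fraction of all seeds have, such as a tendency to stay in a given orthant.

If each seed could place its successor at a distance comparable to its own width, a block construction would give survival, which is impossible for $\lambda<\lc$. The difficulty is that the relation between width and age is unknown. The width might be attained only in brief excursions, or might hardly grow with age. A second moment argument produces a seed from a single excursion, provided that the width grew polynomially over the smaller scales. This growth comes from the seeds themselves. A seed launched from the rightmost site, which launches another from its own rightmost site, doubles the displacement.

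\section{Two Launching Inequalities}\label{sec-launch}

In Sections \ref{sec-launch}--\ref{sec-block} we assume that $\lc/2\le\lambda\le\lc$. Then $\lambda|D|\ge1/2$, and looking at the first step gives
\begin{equation}\label{first}
\theta(1)\ge1/3,\qquad P(M_1\ge1)>1/20 .
\end{equation}
There is also an integer $C_0$ such that
\begin{equation}\label{cone}
P(M_t\ge C_0t)\le\min\{e^{-t},\theta(t)\}/20\qquad\text{for all }t\ge1 .
\end{equation}
For (OP) take $C_0=R+1$. For (CP) we have $\theta(t)\ge e^{-t}$, and domination by a branching random walk without deaths gives $P(M_t\ge r)\le2d\exp(-r+\lambda|D|e^Rt)$.

Define the \emph{width} at time $t$ by
\[
w(t)=\min\{r\in\mathbb N:\ P(M_t\ge r)\le\theta(t)/20\}.
\]
It is nondecreasing in $t$, and $2\le w(t)\le C_0t$ for integers $t\ge1$. Also define
\[
\phi(h,t)=P(M_t\ge h\ \text{ or }\ \tau>t),\qquad \Phi(t)=\frac1{w(t)}\sum_{h=0}^{w(t)-1}\phi(h,t)^2 .
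\]
If $s\le t$, the event defining $\phi(h,t)$ is contained in $\{\tau>s\}\cup\{M_s\ge h\}$. Hence
\begin{equation}\label{phi}
\phi(h,t)\le2\theta(s)\qquad\text{whenever }s\le t\text{ and }w(s)\le h .
\end{equation}

For an event $\Pi$, let $\Pi^{x,t}$ be the event that $\Pi$ holds for the marks after time $t$, translated by $(-x,-t)$. It describes the process \emph{launched} at $(x,t)$, and is independent of $\F_t$.

For $\gamma\in(0,1)$, let $S_\gamma(\Pi)$ be the first time at which the right-continuous martingale $P(\Pi\mid\F_t)$ is at least $\gamma$. We say that $\Pi$ is \emph{$\gamma$-secured by time $a$} if $S_\gamma(\Pi)\le a$. By optional stopping,
\begin{equation}\label{secure}
P\big(\Pi,\ S_\gamma(\Pi)\le a\big)\ge\gamma\,P\big(S_\gamma(\Pi)\le a\big).
\end{equation}
If $\Pi\in\F_\tau$, the martingale is constant after time $\tau$, so $\{S_\gamma(\Pi)\le a\}\in\F_{\tau\wedge a}$. This applies to every event of $\F_v$ that is contained in $\{\tau>v\}$.

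The first inequality concerns launches spread out in time.

\begin{lemma}\label{lem-time}
Let $a\ge1$ be an integer, $m=\sum_{s=0}^{a-1}\theta(s)$, and $J\subset\Z_+$ a finite set. Let $\T\subset J$ be a random set and $(X_t)_{t\in J}$ random sites, with $\{t\in\T\}$ and $X_t$ measurable with respect to $\F_t$. For each $(x,t)$, let $\Pi(x,t)\in\F_\tau$ be an event that is $\gamma$-secured by time $a$ with probability at least $\pi>0$. Suppose that
\[
\Pi\supset\{t\in\T\}\cap\Pi(X_t,t)^{X_t,t}\qquad\text{for all }t\in J .
\]
Then, with $S=S_\gamma(\Pi)$,
\begin{itemize}
\item[\bf(a)] $\displaystyle P(S\le\max J+a)\ge\frac{E|\T|}{|J|+m/\pi}$;
\item[\bf(b)] $P(|\T|\ge h,\ S>\max J+a)\le e^{-\kappa h}$ for all $h>0$, where $\kappa=\min\{\pi/(2m),1/a\}$.
\end{itemize}
\end{lemma}

\begin{proof}
We make a sequence of attempts, the first at time $t_1=\min\T$. The attempt at time $t_k$ is the process launched at $(X_{t_k},t_k)$. If its lifetime is $\tau_k$, its \emph{duration} is $\Delta_k=\lceil\tau_k\rceil\wedge a$. It \emph{succeeds} if, for the translated marks, $\Pi(X_{t_k},t_k)$ is $\gamma$-secured by time $a$. We stop at the first success. After a failure, $t_{k+1}$ is the first element of $\T$ that is at least $t_k+\Delta_k$, and we stop if there is none. Let $\nu$ be the number of attempts made.

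The outcome of attempt $k$ is known at time $t_k+\Delta_k$, so the $t_k$ are stopping times. Given $\F_{t_k}$, attempt $k$ has mean duration $m$ and succeeds with probability at least $\pi$. Let $B$ be the event that some attempt succeeds. On $B$ we have $S\le\max J+a$. On $B^c$ the intervals $[t_k,t_k+\Delta_k)$ cover $\T$, so $|\T|\le\sum_{k\le\nu}\Delta_k$.

Summing over attempts gives $P(B)\ge\pi E\nu$ and $E\sum_{k\le\nu}\Delta_k=mE\nu$. Therefore
\[
E|\T|\le|J|P(B)+mE\nu\le(|J|+m/\pi)P(B),
\]
which is (a). For (b), note that $\kappa\Delta_k\le1$ and that $e^x\le1+2x$ on $[0,1]$. Hence
\[
E\big(e^{\kappa\Delta_k};\text{ attempt $k$ fails}\mid\F_{t_k}\big)\le1+2\kappa m-\pi\le1 .
\]
Iterating gives $E\big(\exp(\kappa\sum_{k\le\nu}\Delta_k);B^c\big)\le1$, and (b) follows from Markov's inequality.
\end{proof}

The second inequality concerns launches spread out in space. Fix a time $n\ge1$ and $\sigma\in\{-1,1\}^d$. For an integer $\rho\ge1$, let $U_\rho=\inf\{t:M_t\ge\rho\}$. Let $E_\rho$ be the event that $U_\rho\le n$ and that $\xi_{U_\rho}$ contains a site $y\in O_\sigma$ with $\sigma_1y_1=\|y\|\ge\rho$. On $E_\rho$, let $Y_\rho$ be the first such site in lexicographic order. Then $\rho\le\|Y_\rho\|<\rho+R$, and every path from the origin to $(Y_\rho,U_\rho)$ stays in $\Lambda_{\rho+R}$.

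\begin{lemma}\label{lem-space}
Let $G(y,s)\subset\{\tau>n\}$, for $y\in\Z^d$ and $s\le n$, be a measurable family of events, each of probability at least $\pi>0$. Then
\[
P\Big(\bigcup_{w(n)/2\le\rho<w(n)}E_\rho\cap G(Y_\rho,U_\rho)^{Y_\rho,U_\rho}\Big)\ge\frac{c\,\theta(n)\,\pi^2}{\Phi(n)} .
\]
\end{lemma}

\begin{proof}
Write $w=w(n)$. Let $Z$ be the number of events in the union that occur, and let $N=\sum_{w/2\le\rho<w}P(E_\rho)$. By symmetry and the definition of $w$,
\[
P(E_\rho)\ge\frac{P(M_n\ge\rho)}{d2^d}\ge c\theta(n)\qquad\text{for }\rho<w .
\]
Since $w\ge2$, this gives $N\ge cw\theta(n)$. The strong Markov property gives $EZ\ge\pi N$.

Let $\rho\le\rho'$ and $h=\lfloor(\rho'-\rho-R)^+/2\rfloor$. The event $F=\{M_n\ge h\text{ or }\tau>n\}$ contains every $G(y,s)$. It depends only on the marks attached to sites of norm less than $h$, and is the sure event if $h=0$. On $E_\rho\cap E_{\rho'}$ we have $U_\rho\le U_{\rho'}$ and $\|Y_\rho-Y_{\rho'}\|\ge2h$. So, given $\F_{U_{\rho'}}$, the events $F^{Y_\rho,U_\rho}$ and $F^{Y_{\rho'},U_{\rho'}}$ depend on disjoint sets of future marks, and the second has probability $\phi(h,n)$. It follows that
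\[
P\big(E_\rho,\ E_{\rho'},\ F^{Y_\rho,U_\rho},\ F^{Y_{\rho'},U_{\rho'}}\big)
\le\phi(h,n)\,P\big(E_\rho,\ F^{Y_\rho,U_\rho}\big)=\phi(h,n)^2P(E_\rho).
\]
For fixed $\rho$, each value of $h$ arises from at most $R+2$ values of $\rho'$. Hence $EZ^2\le2(R+2)Nw\Phi(n)$. The conclusion follows from $P(Z>0)\ge(EZ)^2/EZ^2$.
\end{proof}

\section{Growth of the Maximal Displacement}\label{sec-growth}

In this section we show that $\Phi$ is of order $\theta^2$ at a suitable scale, so that the bound in Lemma \ref{lem-space} loses only a constant factor. Define the nondecreasing, nonnegative sequences
\[
f_k=-\log_2\theta(2^k),\qquad y_k=\log_2w(2^k),\qquad k\ge0,
\]
and fix the constants
\[
K=2^{24},\qquad\alpha=1/100,\qquad\delta=1/1000 .
\]

\begin{proposition}\label{prop-growth}
Suppose that $j\ge0$ satisfies
\begin{equation}\label{slow}
f_j-f_k\le\delta(j-k)\qquad\text{for all }0\le k\le j .
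\end{equation}
Then there exists $i\in\{0,\dots,j\}$ such that $w(2^i)\ge cw(2^j)$ and $\Phi(2^i)\le C\theta(2^j)^2$.
\end{proposition}

We need two lemmas. The first is a discrete form of the rising sun lemma.

\begin{lemma}\label{lem-sun}
Let $g_a\le g_{a+1}\le\dots\le g_b$ and $\beta>0$. The number of $k\in[a,b]$ such that $g_k-g_{k'}>\beta(k-k')$ for some $k'\in[a,k)$ is at most $(g_b-g_a)/\beta$.
\end{lemma}

\begin{proof}
Take the largest such $k$ and a corresponding $k'$, and repeat among the indices not exceeding $k'$. The resulting intervals $(k',k]$ are disjoint and cover all the indices in question. Each has length less than $(g_k-g_{k'})/\beta$.
\end{proof}

Call a scale $n=2^k$ \emph{regular} if $f_k-f_{k'}\le(k-k')/2$ for all $0\le k'\le k$. Call it \emph{good} if in addition $\theta(Kn)\ge\frac34\theta(n)$. At a regular scale, $\theta(s)\le(2n/s)^{1/2}\theta(n)$ for $1\le s\le n$, and $\theta(0)\le3\theta(1)\le3n^{1/2}\theta(n)$. Therefore
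\begin{equation}\label{mean}
\sum_{s=0}^{7n-1}\theta(s)\le12\,n\theta(n).
\end{equation}

Let $\oxi_t=\max\{y_1:y\in\xi_t\}$ be the rightmost position at time $t$, with $\max\emptyset=-\infty$. By symmetry,
\begin{equation}\label{half}
P(\oxi_t\ge0)\ge\theta(t)/2 .
\end{equation}
For $W>0$ define
\[
q(n,W)=\frac1{n\theta(n)}\sum_{t=2n}^{3n-1}P(\oxi_t\ge W)\ \in[0,1].
\]
The next lemma says that between two good scales we can either increase $q$ or, once it has reached $1/16$, double the displacement.

\begin{lemma}\label{lem-double}
Let $n$ and $n'\ge Kn$ be good scales. Then for all $W>0$ and $k\in\{1,2\}$,
\[
q(n',kW)\ge\min\{1/16,\ 16\,q(n,W)^k\}.
\]
\end{lemma}

\begin{proof}
Write $q=q(n,W)$, which we may assume is positive. In this proof all times are integers, ``secured'' means $\frac14$-secured, and $X_t$ is a rightmost site of $\xi_t$. Let $\Pi_k(v)=\{\oxi_v\ge kW\}\in\F_\tau$.

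Let $n\le v\le Kn$. The variable $P(\Pi_0(v)\mid\F_n)$ vanishes outside $\{\tau>n\}$, and by \eqref{half} its mean is at least $\frac38\theta(n)$. Hence $\Pi_0(v)$ is secured by time $n$ with probability at least $\theta(n)/8$.

We now apply Lemma \ref{lem-time}(a) twice, with
\[
J=\{2n,\dots,3n-1\},\qquad\T=\{t\in J:\oxi_t\ge W\},\qquad E|\T|=qn\theta(n),
\]
and we bound $m$ by \eqref{mean}. Taking $\Pi(x,t)=\Pi_0(v-t)$ and $a=n$ shows that, for $4n\le v\le Kn$, the event $\Pi_1(v)$ is secured by time $4n$ with probability at least $q\theta(n)/97$. Taking $\Pi(x,t)=\Pi_1(v-t)$ and $a=4n$ shows that, for $7n\le v\le Kn$, the event $\Pi_2(v)$ is secured by time $7n$ with probability at least $q^2\theta(n)/1165$. So for $k\in\{1,2\}$ and $7n\le v\le Kn$, the event $\Pi_k(v)$ is secured by time $7n$ with probability at least $q^k\theta(n)/1200$.

Finally, fix $u\in[2n',3n')$ and apply Lemma \ref{lem-time}(a) with
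\[
J=\{u-Kn,\dots,u-7n\},\qquad\T=\{t\in J:\oxi_t\ge0\},\qquad\Pi(x,t)=\Pi_k(u-t),
\]
and $a=7n$. Here $|J|\ge Kn/2$ and $m/\pi\le14400\,n/q^k$. Since $J\subset[0,3n']$ and $n'$ is good, \eqref{half} gives $E|\T|\ge\frac38|J|\theta(n')$. Put $z=Kq^k/28800$. By \eqref{secure},
\[
\frac{P(\oxi_u\ge kW)}{\theta(n')}\ge\frac14\cdot\frac38\cdot\frac z{1+z}\ge\min\Big\{\frac1{16},\frac z{32}\Big\}.
\]
Our choice of $K$ gives $z/32\ge16q^k$. Averaging over $u$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-growth}]
Let $l$ be the largest integer in $[0,j]$ such that
\begin{equation}\label{def-l}
y_j-y_{j-l}\le\alpha l .
\end{equation}
It exists because $l=0$ qualifies. Put $i=j-l$ and $w=w(2^i)$. We will show that
\begin{equation}\label{Phi}
\Phi(2^i)\le C4^{\delta l}\,\theta(2^j)^2
\end{equation}
and that $l\le C$. Together with \eqref{def-l}, these prove the proposition.

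\smallskip\noindent\textbf{Step 1: proof of \eqref{Phi}.}
The maximality of $l$ and \eqref{slow} give, for $0\le s\le i$,
\[
w(2^{i-s})\le2^{-\alpha s}w,\qquad\theta(2^{i-s})\le2^{\delta(l+s)}\theta(2^j).
\]
In particular $2^{-\alpha i}w\ge w(1)\ge2$. Fix an integer $h\in[0,w)$. If $h\ge2^{-\alpha i}w$, let $s\in[1,i]$ be the least integer with $2^{-\alpha s}w\le h$. Then $\phi(h,2^i)\le2\theta(2^{i-s})$ by \eqref{phi}. If $h<2^{-\alpha i}w$, let $s=i$. Then $\phi(h,2^i)\le1\le3\theta(2^{i-s})$ by \eqref{first}. In both cases $2^{\alpha s}\le4w/(h+1)$. Since $\delta/\alpha=1/10$, we obtain
\[
\phi(h,2^i)\le3\cdot2^{\delta l}\Big(\frac{4w}{h+1}\Big)^{1/10}\theta(2^j).
\]
Squaring and averaging over $h$ gives \eqref{Phi}.

\smallskip\noindent\textbf{Step 2: there are many good scales.}
We may assume that $l\ge100$. Consider the indices $k\in[i,j-24]$. If $2^k$ is not regular, then some $k'<k$ satisfies
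\[
(k-k')/2<f_k-f_{k'}\le\delta(j-k').
\]
This gives $j-k'\le l+2\delta(j-k')$, so $j-k'\le2l$. By Lemma \ref{lem-sun} on $[(j-2l)^+,j]$ and \eqref{slow}, there are at most $4\delta l$ such $k$. Moreover,
\[
\sum_{k=i}^{j-24}(f_{k+24}-f_k)\le24(f_j-f_i)\le24\delta l,
\]
and $\log_2(4/3)>1/3$. So at most $72\delta l$ indices have $\theta(K2^k)<\frac34\theta(2^k)$. At least $l/2$ indices therefore give good scales. Keeping one residue class modulo $24$, we find good scales
\[
2^i\le n_1<\dots<n_r\le2^j/K,\qquad\text{with }n_{s+1}\ge Kn_s\text{ and }r\ge l/48 .
\]

\smallskip\noindent\textbf{Step 3: $l$ is bounded.}
Fix an integer $u\in[2n_1,3n_1)$. Apply Lemma \ref{lem-space} with $n=2^i$, $\sigma=(1,\dots,1)$ and $G(y,s)=\{\oxi_{u-s}\ge0\}$. These events are contained in $\{\tau>2^i\}$, and have probability at least $\frac38\theta(n_1)\ge\frac38\theta(2^j)$. The first coordinate of each $Y_\rho$ is at least $w/2$. So \eqref{Phi} gives $P(\oxi_u\ge w/2)\ge c4^{-\delta l}\theta(2^i)$, and hence
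\[
q(n_1,w/2)\ge c4^{-\delta l}.
\]
By Lemma \ref{lem-double} with $k=1$, there is an integer $r_0\le\delta l/2+C$ such that $q(n_{r_0},w/2)\ge1/16$, provided that $r_0\le r$. If $r_0>r$, then $l/48\le\delta l/2+C$ and we are done. Otherwise Lemma \ref{lem-double} with $k=2$, applied $r-r_0$ times, gives $q(n_r,W')\ge1/16$ for $W'=2^{r-r_0-1}w$. Since $3n_r\le2^j$,
\[
P(M_{2^j}\ge W')\ge\theta(n_r)/16>\theta(2^j)/20 .
\]
Thus $w(2^j)>W'$. Comparing with \eqref{def-l},
\[
\frac l{100}\ge y_j-y_i\ge r-r_0-1\ge\frac l{48}-\frac l{2000}-C,
\]
and so $l\le C$.
\end{proof}

\section{A Block Construction}\label{sec-block}

In this section we prove the following criterion for survival.

\begin{proposition}\label{prop-block}
There exist an integer $\mu\ge3$ and a number $\eta>0$, depending only on $D$, with the following property. If some $j\ge0$ satisfies \eqref{slow} and
\begin{equation}\label{flat}
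f_{j+\mu}-f_j\le\eta,\qquad y_{j+\mu}-y_j\le8\mu,
\end{equation}
then $P(\tau=\infty)>0$.
\end{proposition}

We will choose $\mu$ and an auxiliary parameter $b\in(0,1/2)$ at the end, and set
\[
\eta=b^{2^{d+1}}/20 .
\]
The constants $c,C$ below do not depend on $\mu$ or $b$. Take $i$ from Proposition \ref{prop-growth} and define
\[
n=2^j,\qquad H=2^{\mu-2}n,\qquad W=w(2^i)/2,\qquad L=w(4H),\qquad L_1=2L+R .
\]
Then $n$ is regular, $H\ge2n$, and
\begin{equation}\label{sizes}
\theta(4H)\ge(1-\eta)\theta(n),\qquad 1\le W\le L/2,\qquad L_1\le C2^{8\mu}W .
\end{equation}

Say that a set $A\subset\Z^d$ is \emph{$(x,\sigma)$-ready} if, with probability at least $1-b$, the process started from $A$ and restricted to $x+\Lambda_L$ meets $x+O_\sigma$ at no fewer than $2^{-d}H$ of the times $0,1,\dots,H-1$. This property is increasing in $A$, and depends only on $A\cap(x+\Lambda_L)$. Ready sets are nonempty.

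We first show that a fixed fraction of the infections that reach age $n$ are likely to be ready at a prescribed later time. Let $\zeta$ be the process started from the origin and restricted to $\Lambda_L$.

\begin{lemma}\label{lem-seed}
For every $\sigma$ and every time $u\in[n,2H]$, there is an event $G_{u,\sigma}\in\F_n$, contained in $\{\tau>n\}$, such that $P(G_{u,\sigma})\ge2^{-d-1}\theta(n)$ and
\[
P\big(\zeta_u\text{ is $(0,\sigma)$-ready}\mid\F_n\big)\ge1-b\qquad\text{on }G_{u,\sigma}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_\sigma$ be the event that $\zeta$ meets $O_\sigma$ at no fewer than $2^{-d}H$ of the times $u,u+1,\dots,u+H-1$. Define
\[
G_{u,\sigma}=\{P(\Gamma_\sigma^c\mid\F_n)\le b^2\}\subset\{\tau>n\}.
\]
By the Markov property, $\zeta_u$ fails to be $(0,\sigma)$-ready exactly when $P(\Gamma_\sigma^c\mid\F_u)>b$. On $G_{u,\sigma}$ this has conditional probability at most $b$ given $\F_n$, by Markov's inequality.

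It remains to bound $P(G_{u,\sigma})$. Let $V=\{M_{4H}\ge L\}$. If $\tau>4H$ and $V$ fails, then $\zeta=\xi$ up to time $4H$, so some $\Gamma_\sigma$ occurs. The events $V$ and $\Gamma_\sigma$ are increasing in the arrows and decreasing in the recoveries. The Harris--FKG inequality for the marks after time $n$ gives
\begin{equation}\label{fkg}
P(V^c\mid\F_n)\prod_\sigma P(\Gamma_\sigma^c\mid\F_n)\le P(\tau\le4H\mid\F_n).
\end{equation}
Now $P(V)\le\theta(n)/20$ by the definition of $L$, and $P(n<\tau\le4H)\le\eta\theta(n)$ by \eqref{sizes}. By Markov's inequality, each of the events
\[
\{P(V\mid\F_n)>1/2\},\qquad\{\tau>n,\ P(\tau\le4H\mid\F_n)>10\eta\}
\]
has probability at most $\theta(n)/10$. On the rest of $\{\tau>n\}$, the product over $\sigma$ in \eqref{fkg} is at most $20\eta=(b^2)^{2^d}$, so some $G_{u,\sigma}$ occurs. These $2^d$ events have equal probability by symmetry, and the lemma follows.
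\end{proof}

Next we show that a ready set is very likely to produce another one, displaced in the direction that it prefers. The preference of the new set can be prescribed as a function of its position.

\begin{lemma}\label{lem-step}
Let $A$ be $(x,\sigma)$-ready, and let $\sigma':\Z^d\to\{-1,1\}^d$ be any map. With probability at least $1-2b-\exp(-c2^\mu)$, the process started from $A$ and restricted to $x+\Lambda_{2L_1}$ is $(x',\sigma'(x'))$-ready at time $2H$, for some $x'$ such that
\begin{equation}\label{move}
x'-x\in O_\sigma,\qquad\sigma_1(x'_1-x_1)\ge W,\qquad\|x'-x\|\le L_1 .
\end{equation}
\end{lemma}

\begin{proof}
We may take $x=0$. Let $\Pi$ be the event in the statement, and let $J=\{0,\dots,H-1\}$. Let $\T$ be the set of $t\in J$ at which the process started from $A$ and restricted to $\Lambda_L$ meets $O_\sigma$. For $t\in\T$, let $X_t$ be its first site in $O_\sigma$ in lexicographic order. Since $A$ is ready, $P(|\T|<2^{-d}H)\le b$.

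Define $E_\rho,U_\rho,Y_\rho$ as in Lemma \ref{lem-space}, for the time $2^i$ and the given $\sigma$. For $z\in\Z^d$ and $t\in J$, let $\Pi(z,t)$ be the event that, for some $\rho\in[W,2W)$,
\begin{itemize}
\item $E_\rho$ occurs, and
\item the process started from $Y_\rho$ at time $U_\rho$ and restricted to $Y_\rho+\Lambda_L$ is $(Y_\rho,\sigma'(z+Y_\rho))$-ready at time $2H-t$.
\end{itemize}
This event belongs to $\F_{2H-t}$ and is contained in $\{\tau>2H-t\}$, so it belongs to $\F_\tau$.

Suppose that $t\in\T$ and that $\Pi(X_t,t)^{X_t,t}$ occurs. Let $Y$ be the corresponding site $Y_\rho$ of the launched process. Then $x'=X_t+Y$ satisfies \eqref{move}, because $X_t$ and $Y$ both lie in $O_\sigma$, $\sigma_1Y_1\ge W$, and $\|x'\|\le L+2W+R\le L_1$. All the paths involved stay in $\Lambda_{L_1+L}\subset\Lambda_{2L_1}$. Hence $\Pi$ occurs.

Apply Lemma \ref{lem-space} at time $2^i$ to the events
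\[
G(y,s)=G_{2H-t-s,\ \sigma'(z+y)}
\]
of Lemma \ref{lem-seed}. This is allowed because $2H-t-s\in[n,2H]$ and $n\ge2^i$. By Proposition \ref{prop-growth}, the union in Lemma \ref{lem-space} has probability at least
\[
c\,\theta(2^i)\,\theta(n)^2/\Phi(2^i)\ge c\theta(n).
\]
If its $\rho$-th event occurs, then $P(\Pi(z,t)\mid\F_{U_\rho+n})\ge1-b$ by the strong Markov property. So $\Pi(z,t)$ is $(1-b)$-secured by time $2n$ with probability at least $c\theta(n)$.

We can now use Lemma \ref{lem-time}(b) with $a=2n$ and $h=2^{-d}H$. By \eqref{mean}, $\kappa\ge c/n$. Hence $\Pi$ is $(1-b)$-secured by time $H+2n$ with probability at least $1-b-\exp(-c2^\mu)$, and \eqref{secure} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-block}]
Call $(x,\sigma)$ \emph{admissible} if $|x_k|\le L_1$ and $\sigma_kx_k\le0$ for $k=2,\dots,d$. For $a\in\Z$, say that a set is \emph{ready at $a$} if it is $(x,\sigma)$-ready for some admissible pair with $|x_1-aL_1|\le L_1$. Put
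\[
k_0=\lceil2L_1/W\rceil+1\le C2^{8\mu},\qquad T=2Hk_0 .
\]

Let $A$ be ready at $a$, and let $a'\in\{a-1,a+1\}$. Apply Lemma \ref{lem-step} $k_0$ times in succession, using the Markov property. Each time, choose $\sigma'(x')$ so that
\[
\sigma'_1(x')\,(x'_1-a'L_1)\le0,\qquad\sigma'_k(x')\,x'_k\le0\quad\text{for }k\ge2 .
\]
If all the steps succeed, then by \eqref{move} all the pairs obtained are admissible. After the first step, the first coordinate is within $3L_1$ of $a'L_1$. Each later step moves it toward $a'L_1$ by an amount in $[W,L_1]$. So a distance greater than $L_1$ drops by at least $W$, and a distance at most $L_1$ remains at most $L_1$. After $k_0$ steps the process is therefore ready at $a'$. All the paths used lie in
\[
Q_a=(aL_1,0,\dots,0)+\Lambda_{6L_1}.
\]
We conclude that the process started from $A$ and restricted to $Q_a$ is, at time $T$, ready at both $a-1$ and $a+1$, except with probability at most
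\begin{equation}\label{fail}
2k_0\big(2b+e^{-c2^\mu}\big)\le C2^{8\mu}\big(b+e^{-c2^\mu}\big).
\end{equation}

Now start the process from $\Lambda_L$. This set is ready at $0$, since $(0,\sigma)$-ready sets exist by Lemma \ref{lem-seed} and readiness is increasing. For $(a,s)\in\Z\times\Z_+$, declare $(a,s)$ \emph{closed} if $\xi^{\Lambda_L}_{sT}$ is ready at $a$, but its continuation restricted to $Q_a$ fails to be ready at both $a-1$ and $a+1$ at time $(s+1)T$. Otherwise declare it \emph{open}. If there is an infinite open path from $(0,0)$ with steps $(\pm1,1)$, then $\xi^{\Lambda_L}$ survives.

The sets $Q_a$ and $Q_{a'}$ are disjoint when $|a-a'|>12$. So, given $\F_{sT}$, the states in row $s$ form a $12$-dependent family, and each is closed with probability at most \eqref{fail}. We use two standard facts. Oriented site percolation on $\Z\times\Z_+$ percolates at some density $p_0<1$ \cite{Durrett}. There is also an absolute constant $\gamma_0>0$ such that every $12$-dependent Bernoulli family on $\Z$ with marginals at least $1-\gamma_0$ dominates an independent family of density $p_0$ \cite{LSS}.

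Choose first $\mu$ large and then $b$ small, so that \eqref{fail} is at most $\gamma_0$. Applying the domination row by row, we see that $\xi^{\Lambda_L}$ survives with positive probability. Since $\Lambda_L$ is finite, so does $\xi$.
\end{proof}

\section{Proofs of Theorems \ref{thm-main} and \ref{thm-near}}\label{sec-proof}

We will use a simple comparison. In the standard monotone coupling of $\lambda\le\lambda'$, the two processes agree up to an integer time $t$ if the smaller one stays in $\Lambda_r$ and no additional arrow starts in $\Lambda_r$ before time $t$. Hence
\begin{equation}\label{couple}
\theta_{\lambda'}(t)\le\theta_\lambda(t)+P_\lambda(M_t\ge r)+(\lambda'-\lambda)|D|(2r+1)^dt .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-main}]
(a) Take $\mu$ and $\eta$ from Proposition \ref{prop-block}, and set
\[
\eps=\tfrac18\min\{\delta,\ \eta/\mu\}.
\]
Let $\lc/2\le\lambda<\lc$, and suppose that $f_N\le\eps N$ for some integer $N\ge\mu$. We count the indices $j\in\{0,\dots,N-\mu\}$ at which a hypothesis of Proposition \ref{prop-block} fails.
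\begin{itemize}
\item By Lemma \ref{lem-sun}, \eqref{slow} fails for at most $f_N/\delta\le N/8$ indices.
\item Since $\sum_j(f_{j+\mu}-f_j)\le\mu f_N$, the first condition in \eqref{flat} fails for at most $\mu f_N/\eta\le N/8$ indices.
\item Since $\sum_j(y_{j+\mu}-y_j)\le\mu y_N$, the second fails for at most $y_N/8\le(N+\log_2C_0)/8$ indices.
\end{itemize}
If $N$ exceeds some $N_0=N_0(D)$, an index remains that satisfies all three conditions. Then $P(\tau=\infty)>0$, which contradicts $\lambda<\lc$. Hence $\theta_\lambda(2^N)<2^{-\eps N}$ for all $N>N_0$. This gives
\[
\theta_\lambda(t)\le Ct^{-\eps}\qquad\text{for all }t\ge1,
\]
with $C$ independent of $\lambda\in[\lc/2,\lc)$. Smaller values of $\lambda$ are covered by monotonicity. For $\lambda=\lc$, take $\lambda'=\lc$ in \eqref{couple}, bound $P_\lambda(M_t\ge r)$ by its value at $\lc$, and let first $\lambda\uparrow\lc$ and then $r\to\infty$.

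(b) By monotonicity we may take $\lambda=\lc$. For $r\ge C_0$ and $t=\lfloor r/C_0\rfloor$, part (a) and \eqref{cone} give
\[
P(M\ge r)\le\theta(t)+P(M_t\ge C_0t)\le Cr^{-\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-near}]
(a) Reversing time gives $P(0\in\xi_t^{\Z^d})=\theta(t)$. If $\tau\le t$ and $M_t<C_0t$, then $\Sigma\le Ct^{d+1}$. Take $t$ to be a small multiple of $v^{1/(d+1)}$, and use Theorem \ref{thm-main}(a) and \eqref{cone}.

(b) We may assume that $\lambda-\lc\le1$. Apply \eqref{couple} to the parameters $\lc\le\lambda$, with $r=C_0t$. This gives
\[
P_\lambda(\tau=\infty)\le Ct^{-\eps}+C(\lambda-\lc)t^{d+1}.
\]
Now take $t=\lceil(\lambda-\lc)^{-1/(d+2)}\rceil$.

(c) We follow the argument of Duminil-Copin and Tassion \cite{DT}. By Theorem \ref{thm-main}, there is an integer $1\le T\le C(\lc-\lambda)^{-1/\eps}$ with $\theta_{\lc}(T)<(\lc-\lambda)/2$. Let $o=(0,0)$ and $Q=\{(x,t):0\le t<T,\ \|x\|\le Rt\}$. For $o\in B\subset Q$ and $p\in[0,1]$, define
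\[
\varphi_p(B)=p\sum_{(u,v)}P_p(\text{there is a path from $o$ to $u$ inside }B),
\]
where the sum is over the possible arrows from $u\in B$ to $v\notin B$.

Let $\mathcal B$ be the set of points of $Q$ from which no path reaches time $T$. The event $\{\mathcal B=B\}$ does not depend on the arrows with both ends in $B$. So Russo's formula gives
\[
\frac d{dp}\theta_p(T)=\frac1{p(1-p)}E_p\big(\varphi_p(\mathcal B);\ o\in\mathcal B\big).
\]
Suppose that $\varphi_\lambda(B)\ge1/2$ for every $B$. Since $\varphi_p$ increases with $p$, the derivative is then at least $2(1-\theta_p(T))\ge1$ on $[\lambda,\lc]$. This contradicts the choice of $T$. Hence $\varphi_\lambda(B)<1/2$ for some $B$.

Decomposing a path at its first exit from $B$, and using the Markov property, we get $\theta(t+T)\le\varphi_\lambda(B)\theta(t)$. Thus $\theta(t)\le2^{-\lfloor t/T\rfloor}$. Finally, $M\ge r$ implies $\tau>\lceil r/R\rceil$, and the claim follows.
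\end{proof}

\end{document}
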